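\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introhard}{Theorem \ref{thm:hard}}
\newtheorem*{introalg}{Theorem \ref{thm:alg}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\poly}{\mathrm{poly}}

\title{Hardness and algorithms for low-distortion embeddings\\ into spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimum-distortion embeddings of an unweighted graph $G$ into a 1-dimensional space that must be a part of $G$. The basic case is the tree spanner problem, in which the host is a spanning tree. An $\cO(\log n)$-approximation has been known since 2004, while the best lower bound was a factor of $2$. We determine the approximability of the problem up to a factor of $\cO(\log\log n)$, and up to a constant factor when the optimum is bounded. More precisely, we give
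\begin{itemize}
\item a reduction showing that, for every constant $K$, it is NP-hard to find a spanning tree of distortion $K$ in a graph that has one of distortion $7$. Under the Exponential Time Hypothesis, polynomial-time algorithms incur distortion $\Omega(\log n/\log\log n)$ on such graphs;
\item an algorithm that runs in time $2^{\poly(c)}\cdot\poly(n)$ and finds a spanning tree of distortion $\cO(c^4\log n/\log\log n)$ whenever one of distortion $c$ exists.
\end{itemize}
The lower bounds extend to spanning subgraphs of any fixed cycle rank, of any fixed treewidth, or excluding any fixed clique on at least three vertices as a minor.
\end{abstract}

\section{Introduction}

A low-distortion embedding replaces a metric space by a simpler one with nearly the same distances. A basic algorithmic question is whether a good embedding can be found whenever one exists. That is, if the input embeds with distortion $c$, can we compute in polynomial time an embedding whose distortion depends only on $c$?

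For unweighted graphs and 1-dimensional hosts the answer is often positive. It is positive for the line~\cite{BDG} and for trees~\cite{BIS,CDNRV}. Carpenter, Fomin, Lokshtanov, Saurabh and Sidiropoulos~\cite{CFLSS} proved it for the subdivisions of any fixed graph $H$. In all these results the algorithm builds the host from new vertices and edges.

In network design the host usually has to consist of links that already exist. For trees this gives the \emph{tree spanner} problem~\cite{CC}, also called \emph{minimum max-stretch spanning tree}: find a spanning tree $T$ of $G$ that minimizes the largest ratio $d_T(u,v)/d_G(u,v)$. Emek and Peleg~\cite{EP} gave an $\cO(\log n)$-approximation. To our knowledge it has remained open whether a constant factor is achievable, and even whether one can achieve distortion bounded by some function of the optimum.

We answer both questions negatively, assuming $\mathrm{P}\neq\mathrm{NP}$. Under the Exponential Time Hypothesis (ETH) we also determine, up to a constant factor, the best distortion achievable in polynomial time when the optimum is bounded.

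\subsection{Our contribution}

Throughout, $G$ is a connected unweighted graph on $n$ vertices. A \emph{tree $c$-spanner} is a spanning tree of distortion at most $c$. Our main result is proved in Section~\ref{sec:hard}.

\begin{introhard}
Consider graphs that have a tree $7$-spanner.
\begin{enumerate}
\item For every constant $K\geq7$, it is NP-hard to distinguish them from graphs with no tree $K$-spanner.
\item For every $\varepsilon>0$, no polynomial-time algorithm finds a tree $(\log n)^{1-\varepsilon}$-spanner in all large such graphs, unless NP has quasi-polynomial-time algorithms.
\item Under ETH there is $\gamma>0$ such that no polynomial-time algorithm finds a tree $(\gamma\log n/\log\log n)$-spanner in all large such graphs. Moreover, for every constant $K\geq 7$, no algorithm finds a tree $K$-spanner in them in time $2^{\cO(n^{\gamma/K})}$.
\end{enumerate}
\end{introhard}

Thus the tree spanner problem has no constant-factor approximation unless $\mathrm{P}=\mathrm{NP}$. Under ETH, the ratio of Emek and Peleg is optimal up to a factor of $\cO(\log\log n)$. The tree that witnesses distortion $7$ has additive error at most $6$, so the lower bounds also apply to additive tree spanners. Corollary~\ref{cor:hosts} extends them to hosts with cycles.

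The factor $\log\log n$ cannot be removed from the third statement. This follows from our second result, proved in Section~\ref{sec:alg}.

\begin{introalg}
There is an algorithm that, given $G$ and integers $c\geq1$ and $m\geq2$, either correctly reports that $G$ has no tree $c$-spanner, or finds a spanning tree of distortion $\cO(c^4(1+\log_m n))$. It runs in time $2^{\cO(c^6m\log(cm))}\cdot n^{\cO(1)}$. In particular, distortion $\cO(c^4\log n/\log\log n)$ is achievable in time $2^{\poly(c)}\cdot n^{\cO(1)}$.
\end{introalg}

Fix $c\geq7$, assume ETH, and consider graphs with a tree $c$-spanner. By the two theorems, the best distortion achievable in polynomial time is $\Theta(\log n/\log\log n)$. For every sufficiently large constant $K$, the time needed to achieve distortion $K$ is $2^{n^{\Theta(1/K)}}$. When the optimum is unbounded we do not close the gap: the best approximation ratio lies between $\Omega(\log n/\log\log n)$ and $\cO(\log n)$.

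\subsection{Related work}

\paragraph{Embedding into spanning trees.}
Cai and Corneil~\cite{CC} showed that the existence of a tree $c$-spanner can be decided in polynomial time for $c\leq2$, and is NP-complete for every fixed $c\geq4$. Peleg and Reshef~\cite{PR} ruled out approximation ratios below $(1+\sqrt5)/2$. This was improved to all ratios below $2$; see Galbiati~\cite{Gal} and Liebchen and W\"unsch~\cite{LW}. After Emek and Peleg, Dragan and K\"ohler~\cite{DK} gave a second $\cO(\log n)$-approximation. The problem is fixed-parameter tractable on graphs of bounded degree~\cite{FGL} and on apex-minor-free graphs~\cite{DFG}. Both papers also treat spanners of bounded treewidth.

The closest earlier result is due to Papoutsakis~\cite{Pap}. He requires the output to be \emph{$v$-concentrated}, a condition that generalizes being a breadth-first search tree from a given vertex $v$. For this restricted problem, and optimum $7$ or more, he rules out ratio $(\log n)^{1-\varepsilon}$ unless 3-SAT has a quasi-polynomial-time algorithm. Our reduction also amplifies a gap by repeating a satisfiability gadget over many levels. The new point is that it is sound against all spanning trees. Our use of set splitting to encode two disjoint connected sets goes back to Brouwer and Veldman~\cite{BV}.

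\paragraph{Embedding into abstract 1-dimensional spaces.}
When the host need not be a subgraph, constant-factor approximations are known for trees~\cite{BIS,CDNRV}, outerplanar graphs~\cite{CDNRV} and $K_{2,t}$-minor-free graphs~\cite{ADG}. For subdivisions of a fixed graph there are a $\poly(c)$-distortion algorithm and an exact FPT algorithm~\cite{CFLSS}. The best spanning tree can be worse than the best abstract tree by a factor of $\Omega(\log n/\log\log n)$~\cite{BIS}. That gap limits one particular lower bound on the optimum, and does not imply computational hardness.

\section{Notation and definitions}

We write $d_G$ for the shortest-path distance in $G$, and $G[A]$ for the subgraph induced by $A\subseteq V(G)$. If $S$ is a connected spanning subgraph of $G$, then the identity map from $G$ to $S$ is non-contracting. Its \emph{distortion} is $\max_{u\neq v}d_S(u,v)/d_G(u,v)$. We call $S$ a \emph{$c$-spanner} if this is at most $c$. By the triangle inequality, it suffices to check that $d_S(u,v)\leq c$ for every edge $uv$ of $G$.

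Our graphs have a root $o$. The \emph{height} of a vertex $v$ is $h(v)=d_G(o,v)$. The \emph{cycle rank} of a connected graph is its number of edges minus its number of vertices plus one.

The \emph{size} of a 3-CNF formula is its number of variables plus its number of clauses. By the sparsification lemma~\cite{IPZ}, ETH implies that satisfiability of formulas of size $s$ cannot be decided in time $2^{o(s)}$.

\section{Overview of our results and techniques}

\paragraph{Hardness of approximation.}
Let $T$ be a spanning tree of small distortion, and consider the components of $T-o$. Two adjacent vertices far from $o$ lie in the same component. We build a graph in which this local fact propagates all the way to the root, unless $T$ encodes a satisfying assignment.

The graph is a hierarchy of long \emph{strips}, each carrying a row of child strips. Suppose that all the deepest vertices descending from a strip lie in one component of $T-o$. This component connects them by short paths. The strip is too long for such paths, so they take shortcuts through the parent strip, and they have to do so at many places. We arrange that these shortcuts form a hitting set of a given set system.

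Consecutive children use the same copy of the set system. If they belong to different components, we obtain two disjoint hitting sets, and these encode a satisfying assignment. Otherwise the hypothesis passes to the parent. It cannot hold for the first strip, whose only shortcut is $o$ itself.

\paragraph{Approximation algorithm.}
The known algorithms halve the graph while paying an additive $\cO(c)$ in distortion. We reduce the size by a factor of $m$ at an additive cost that does not depend on $m$.

We grow a tree away from the root, $\poly(c)$ levels at a time. At each level, fewer than $m$ parts of the remaining graph hold more than a $1/m$ fraction of its vertices. A good tree reaches all these large parts through a subtree with only $m\cdot\poly(c)$ vertices, and we can find such a subtree by color-coding. We attach all nearby vertices to it. A remaining part that is small may inherit the error accumulated so far. A large one inherits nothing, because its neighbors are joined by short paths inside the newly built portion of the tree.

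\section{Preliminaries on embeddings into spanning trees}\label{sec:prelim}

This section is needed only for the algorithm. We use the layering partition of $G$, as in~\cite{CDNRV}.

\begin{definition}
A \emph{cone of level $i$} is the vertex set $Q$ of a component of $G[\{v:h(v)\geq i\}]$. Its \emph{base} $B(Q)$ is the set of its vertices of height $i$. For $i\geq1$, the \emph{parent} of $Q$ is the cone of level $i-1$ that contains it.
\end{definition}

The cones form a rooted tree, which we call the \emph{cone tree}, and their bases partition $V(G)$. Two vertices are \emph{close} if they lie in the same base, or in the bases of a cone and its parent. Adjacent vertices are close. If $Q$ has positive level, then every vertex of $B(Q)$ has a neighbor in the base of the parent, and all edges leaving $Q$ are of this kind.

The next lemma is a form of the diameter bound for layering partitions in~\cite{CDNRV}.

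\begin{lemma}\label{lem:base}
Let $T$ be a tree $c$-spanner of $G$. If $x$ and $y$ lie in the same base, then $d_T(x,y)\leq3c^2$.
\end{lemma}

\begin{proof}
Let $x,y\in B(Q)$ be distinct, and let $i$ be the level of $Q$. Let $\mu$ be the vertex common to the three paths of $T$ between $x$, $y$ and $o$. Take a path of $G$ between two of these three vertices, and replace each of its edges by the corresponding path of $T$. The resulting walk visits $\mu$. Hence the original path has a vertex at $T$-distance at most $c/2$ from $\mu$.

Apply this to an $x$--$y$ path inside $Q$, to a shortest $x$--$o$ path, and to a shortest $y$--$o$ path. We obtain vertices $p$, $x'$ and $y'$, respectively, at pairwise $T$-distance at most $c$. Then $h(x')\geq h(p)-c\geq i-c$. So $d_G(x,x')\leq c$ and $d_T(x,x')\leq c^2$. The same holds for $y$ and $y'$, which gives $d_T(x,y)\leq2c^2+c$.
\end{proof}

For a cone $Q$ of positive level, let $G_Q$ be obtained from $G[Q]$ by adding a vertex $\rho$ adjacent to all of $B(Q)$. In $G_Q$ we regard $\{\rho\}$ as the base of the parent of $Q$. Adjacent vertices of $G_Q$ are then close.

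\begin{lemma}\label{lem:cone}
If $G$ has a tree $c$-spanner, then $G_Q$ has a spanning tree $T_Q$ in which any two close vertices are at distance at most $9c^2$.
\end{lemma}

\begin{proof}
Let $T$ be a tree $c$-spanner. Add to the forest $T[Q]$ the vertex $\rho$ and all its edges. The resulting graph is connected. Let $T_Q$ be a breadth-first search tree of it from $\rho$.

Every vertex of $B(Q)$ is adjacent to $\rho$ in $T_Q$. Now let $x,y\in Q$ be close, and let $P$ be their path in $T$. By Lemma~\ref{lem:base}, its length satisfies $|P|\leq3c^2+c$. If $P\subseteq T_Q$ we are done. If $P$ leaves $Q$, then its first exit and its last entry are at vertices of $B(Q)$, so $d_{T_Q}(x,\rho)+d_{T_Q}(y,\rho)\leq|P|+2$.

Otherwise $P$ lies in $T[Q]$ and has an edge $e\notin T_Q$. The cycle of $T_Q+e$ passes through $\rho$, since $T[Q]$ is a forest. So $e$ lies on a path of $T[Q]$ between two vertices of $B(Q)$, and this path has length at most $3c^2$. An end of $e$ is therefore at distance at most $3c^2/2+1$ from $\rho$ in $T_Q$. It follows that
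\[
d_{T_Q}(x,\rho)+d_{T_Q}(y,\rho)\leq|P|+3c^2+2\leq9c^2.\qedhere
\]
\end{proof}

\section{Hardness of embedding into spanning trees}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. All its parts follow from one reduction.

\begin{lemma}\label{lem:reduction}
Given a 3-CNF formula $\varphi$ of size $s$ and an integer $K\geq7$, one can construct in time $(sK)^{\cO(K)}$ a connected bipartite graph $G$ with the following properties.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $G$ has a spanning tree $T$ with $d_T(x,y)\leq d_G(x,y)+6$ for all $x,y$. In particular, $T$ is a tree $7$-spanner.
\item If $G$ has a tree $K$-spanner, then $\varphi$ is satisfiable.
\end{enumerate}
\end{lemma}

\subsection{The construction}

Let $U$ consist of the two literals of every variable of $\varphi$, and one further element $\bot$. Let $E_1,\dots,E_q\subseteq U$ be the sets $\{x,\neg x\}$, one for each variable $x$, and the sets $A\cup\{\bot\}$, one for each clause $A$. A \emph{splitting} is a coloring of $U$ in red and blue in which every $E_i$ contains both colors. A splitting exists if and only if $\varphi$ is satisfiable: the false literals are those that have the color of $\bot$.

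We use the parameters
\[
W=4K^2,\qquad M=2q(2W+1).
\]

\begin{definition}
A \emph{strip} consists of \emph{centers} $z_1,\dots,z_M$ and disjoint copies $U_0,\dots,U_M$ of $U$, whose members we call \emph{elements}. The center $z_j$ is adjacent to all of $U_{j-1}\cup U_j$. The centers are divided into $2q$ \emph{blocks} of $2W+1$ consecutive centers. The blocks are named $(i,-)$ and $(i,+)$, for $1\leq i\leq q$.
\end{definition}

The graph $G$ consists of a root $o$ and strips of depths $1,\dots,K$. There is one strip of depth $1$, and all its centers are adjacent to $o$. For every strip $X$ of depth $d<K$ and every center $z_j$ of $X$, we add a new strip of depth $d+1$, called the \emph{child of $z_j$}. It is joined to $X$ as follows, for each $i$:
\begin{itemize}
\item every center in its block $(i,-)$ is adjacent to all of the copy of $E_i$ in $U_{j-1}$;
\item every center in its block $(i,+)$ is adjacent to all of the copy of $E_i$ in $U_j$.
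\end{itemize}
Here $U_{j-1}$ and $U_j$ are the copies that belong to $X$. This completes the construction.

There are at most $M^K$ strips, each with at most $(M+1)(|U|+1)$ vertices. So $G$ can be built in time $(sK)^{\cO(K)}$. In a strip of depth $d$, the centers have height $2d-1$ and the elements have height $2d$. Every edge joins consecutive heights. Hence $G$ is bipartite and has diameter at most $4K$.

\subsection{From a splitting to a tree}

\begin{lemma}\label{lem:yes}
If a splitting exists, then $G$ has a spanning tree $T$ with $d_T(x,y)\leq d_G(x,y)+6$ for all $x,y$.
\end{lemma}

\begin{proof}
Color every copy of $U$ by the splitting. We define $T$ by choosing, for every vertex other than $o$, a neighbor of smaller height as its parent.

In each strip, the elements of $U_0$ choose $z_1$, and those of $U_M$ choose $z_M$. For $0<j<M$, the red elements of $U_j$ choose $z_j$ and the blue ones choose $z_{j+1}$. The centers of depth $1$ choose $o$. In the child of $z_j$, a center in block $(i,-)$ chooses a blue element of the copy of $E_i$ in $U_{j-1}$. A center in block $(i,+)$ chooses a red element of the copy of $E_i$ in $U_j$. In both cases the chosen element has parent $z_j$.

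Thus all vertices of the child of $z_j$ are descendants of $z_j$ in $T$. Consequently, the vertices of a strip of depth $d$ and of its children have a common ancestor of height $\max(0,2d-3)$. An edge of $G$ whose lower end lies in this strip has both ends among these vertices, and its lower end has height at most $2d$. The edges at $o$ belong to $T$. So the ends of any edge whose lower end has height $t$ have a common ancestor of height at least $t-3$.

Let $P$ be a shortest $x$--$y$ path in $G$, and let $t$ be the least height on $P$. By the previous paragraph, all vertices of $P$ have the same ancestor of height $\max(0,t-3)$. Therefore
\[
d_T(x,y)\leq(h(x)-t)+(h(y)-t)+6\leq d_G(x,y)+6.\qedhere
\]
\end{proof}

\subsection{From a tree to a splitting}

In this subsection $T$ is an arbitrary tree $K$-spanner of $G$. For a strip $X$, let $X^+$ be the set of vertices of $X$, of its children, of their children, and so on. A vertex is \emph{deep} if it lies in a strip of depth $K$.

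\begin{definition}
A component $C$ of $T-o$ \emph{owns} a strip $X$ if it contains all deep vertices of $X^+$.
\end{definition}

\begin{lemma}\label{lem:deep}
Every strip of depth $K$ has an owner.
\end{lemma}

\begin{proof}
The ends of an edge of such a strip have heights $2K-1$ and $2K$. A path between them through $o$ has length at least $4K-1>K$. So their path in $T$ avoids $o$. Since the strip is connected, it lies in one component of $T-o$.
\end{proof}

\begin{lemma}[Shortcut Lemma]\label{lem:shortcut}
Suppose that $C$ owns $X$. Then, for every block of $X$, the component $C$ contains a vertex outside $X^+$ that is adjacent to a center of that block.
\end{lemma}

\begin{proof}
We assign a \emph{position} to each vertex of $X^+$. The center $z_j$ of $X$ and the elements of its copy $U_j$ have position $j$. If $Y$ is the child of $z_j$, then all vertices of $Y^+$ have position $j$ as well. Along an edge of $G[X^+]$ the position changes by at most one. Every position in $\{1,\dots,M\}$ is taken by a deep vertex.

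Let $z_j$ be the middle center of the given block, and let $z_{j'}$ be the middle center of another block. Choose deep vertices $x,x'\in X^+$ with positions $j$ and $j'$. Their path $P$ in $T$ lies in $C$. Since $G$ has diameter at most $4K$, the length of $P$ is at most $4K^2=W$.

As $|j-j'|>W$, the path $P$ leaves $X^+$. Follow it from $x$, and let $uv$ be its first edge with $v\notin X^+$. The only vertices of $X^+$ with neighbors outside $X^+$ are the centers of $X$, so $u$ is one of them. Its position differs from $j$ by at most $W$, so it lies in the given block. Hence $v$ is the required vertex.
\end{proof}

\begin{lemma}\label{lem:no}
If $G$ has a tree $K$-spanner, then a splitting exists.
\end{lemma}

\begin{proof}
If $X$ is the strip of depth $1$, then $o$ is the only vertex outside $X^+$. Since $o$ lies in no component of $T-o$, Lemma~\ref{lem:shortcut} shows that this strip has no owner.

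Now let $X$ be a strip of maximum depth among those with no owner. By Lemma~\ref{lem:deep} its depth is less than $K$. All its children have owners. These owners are not all equal, since a common owner would own $X$. So $X$ has consecutive centers $z_j$ and $z_{j+1}$ whose children are owned by distinct components $C$ and $C'$.

Fix $i$. By Lemma~\ref{lem:shortcut} for block $(i,+)$ of the child of $z_j$, the component $C$ meets the copy of $E_i$ in $U_j$. By the same lemma for block $(i,-)$ of the child of $z_{j+1}$, the component $C'$ meets this same copy. Color $C\cap U_j$ red and the rest of $U_j$ blue. Since $C$ and $C'$ are disjoint, this is a splitting.
\end{proof}

Lemmas~\ref{lem:yes} and~\ref{lem:no} prove Lemma~\ref{lem:reduction}.

\subsection{The lower bounds}

\begin{theorem}\label{thm:hard}
Consider graphs that have a tree $7$-spanner.
\begin{enumerate}
\item For every constant $K\geq7$, it is NP-hard to distinguish them from graphs with no tree $K$-spanner.
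\item For every $\varepsilon>0$, no polynomial-time algorithm finds a tree $(\log n)^{1-\varepsilon}$-spanner in all large such graphs, unless NP has quasi-polynomial-time algorithms.
\item Under ETH there is $\gamma>0$ such that no polynomial-time algorithm finds a tree $(\gamma\log n/\log\log n)$-spanner in all large such graphs. Moreover, for every constant $K\geq 7$, no algorithm finds a tree $K$-spanner in them in time $2^{\cO(n^{\gamma/K})}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For constant $K$ the reduction of Lemma~\ref{lem:reduction} runs in polynomial time. This proves the first statement.

For the others, we run the supposed algorithm on the graph of Lemma~\ref{lem:reduction}, stop it when its time bound expires, and accept if it has returned a tree $K$-spanner. This decides $\varphi$, provided that the distortion guaranteed by the algorithm is at most $K$. There is an absolute constant $A$ such that $\log n\leq AK\log(sK)$. We may assume that $s$ is large.

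For the second statement, let $\varepsilon<1$, fix $p>1/\varepsilon$, and take $K=\lceil\log^p s\rceil$. Then $\log n=\cO(\log^{p+1}s)$. Since $(p+1)(1-\varepsilon)<p$, we have $(\log n)^{1-\varepsilon}\leq K$. The total running time is quasi-polynomial in $s$.

For the third statement, first take $K=\lceil\sqrt s\rceil$. Then $\log n=\cO(\sqrt s\log s)$, so $\log n/\log\log n=\cO(K)$. For small enough $\gamma$ the guaranteed distortion is at most $K$. The total time is $2^{\cO(\sqrt s\log s)}$, contrary to ETH. Finally, let $K$ be constant. Then $n\leq s^{2AK}$. For $\gamma\leq1/(4A)$ the total time is $2^{\cO(\sqrt s)}$, again contrary to ETH.
\end{proof}

Allowing the host a bounded amount of topological complexity does not help.

\begin{corollary}\label{cor:hosts}
Fix $k\geq1$. Theorem~\ref{thm:hard} remains true if trees are replaced throughout by any one of the following classes: graphs of cycle rank at most $k$, graphs of treewidth at most $k$, or $K_{k+2}$-minor-free graphs.
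\end{corollary}

\begin{proof}
We modify the graph $G$ of Lemma~\ref{lem:reduction}, keeping its size $(sK)^{\cO(K)}$.

For cycle rank, take $k+1$ copies of $G$ and join their roots in a path. If $\varphi$ is satisfiable, this graph has a tree $7$-spanner. Otherwise every $K$-spanner has a cycle in each copy, because the joining edges are bridges. Its cycle rank is then at least $k+1$.

For the other two classes, add $k-1$ new vertices to $G$. Join each of them to every other new vertex, and to every vertex of $G$, by a private path of length $K+2$. If $\varphi$ is satisfiable, a tree $7$-spanner of $G$ together with all new paths is a $7$-spanner. It is a subdivision of a tree with $k-1$ universal vertices added. So it has treewidth at most $k$, and hence no $K_{k+2}$ minor.

Suppose that $\varphi$ is unsatisfiable, and let $S$ be a $K$-spanner. Every cycle through a new edge contains an entire new path, so $S$ contains all new edges. A path of length at most $K$ between vertices of $G$ uses no new edge. Thus $S[V(G)]$ is a $K$-spanner of $G$, and it contains a cycle. This cycle and the new paths yield a $K_{k+2}$ minor in $S$.
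\end{proof}

\section{An approximation algorithm for embedding into spanning trees}\label{sec:alg}

In this section we prove Theorem~\ref{thm:alg}. Choose the root $o$ arbitrarily. Until the final proof we assume that $G$ has a tree $c$-spanner. We use the parameters
\begin{itemize}
\item $a=9c^2$ (the bound of Lemma~\ref{lem:cone}),
\item $b=7a^2$ (the additive cost of one step),
\item $\sigma=am(b+1)+1$ (the size of the subtrees that we search for).
\end{itemize}

\subsection{The SPINE algorithm}

Fix a cone $Q$ of positive level. A cone $Q'\subseteq Q$ is \emph{heavy} if $|Q'|>|Q|/m$ and its level exceeds that of $Q$ by at most $b$. The heavy cones form a subtree of the cone tree with root $Q$. Cones of the same level are disjoint, so there are at most $m(b+1)$ heavy cones.

\begin{definition}
A \emph{spine} is a subtree $R$ of $G_Q$ that contains $\rho$, together with a \emph{marked} vertex $r(Q')\in V(R)\cap B(Q')$ for every heavy cone $Q'$. We require the following paths of $R$ to have length at most $a$, and to have union $R$:
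\begin{itemize}
\item the path from $r(Q)$ to $\rho$;
\item for every heavy cone $Q'\neq Q$ with parent $Q''$, the path from $r(Q')$ to $r(Q'')$.
\end{itemize}
\end{definition}

To find a spine we use color-coding.

\begin{theorem}[see Alon, Yuster and Zwick~\cite{AYZ}]\label{thm:hash}
Given $n$ and $\sigma$, one can construct in time $2^{\cO(\sigma)}n^{\cO(1)}$ a family of colorings of an $n$-element set with $\sigma$ colors, such that every subset of size at most $\sigma$ receives distinct colors in one of them.
\end{theorem}

\begin{lemma}\label{lem:spine}
A spine exists, and one can be found in time $\sigma^{\cO(\sigma)}n^{\cO(1)}$.
\end{lemma}

\begin{proof}
Mark an arbitrary vertex in the base of each heavy cone, and take the union of the required paths in the tree $T_Q$ of Lemma~\ref{lem:cone}. This is a spine.

Every spine has at most $\sigma$ vertices. The SPINE algorithm enumerates all abstract trees on at most $\sigma$ nodes, with one node designated for $\rho$ and one for each heavy cone. There are $\sigma^{\cO(\sigma)}$ such patterns, and it keeps those that satisfy the two requirements on the paths. For each pattern it looks for an injective homomorphism into $G_Q$ that sends the designated nodes to $\rho$ and into the appropriate bases.

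To do so it tries every coloring from Theorem~\ref{thm:hash}. For each node $u$ of the rooted pattern, each vertex $v$ and each set $I$ of colors, it records whether the subtree at $u$ has an admissible map that sends $u$ to $v$ and uses exactly the colors of $I$, each once. These entries are computed from the leaves upward, adding one child at a time and trying all bipartitions of $I$. This takes time $2^{\cO(\sigma)}n^{\cO(1)}$ per pattern.
\end{proof}

Let $Z$ be the union of the bases of all cones $Q'\subseteq Q$ that are within distance $a$ of a heavy cone in the cone tree. These cones again form a subtree with root $Q$.

\begin{lemma}\label{lem:extend}
Given a spine, one can compute in polynomial time a spanning tree $F$ of $G_Q[Z\cup\{\rho\}]$ in which any two close vertices are at distance at most $b$.
\end{lemma}

\begin{proof}
Write $G'=G_Q[Z\cup\{\rho\}]$. An edge of $G_Q$ moves at most one step in the cone tree. So a path of length at most $a$ that starts in the base of a heavy cone stays in $G'$. In particular, the spine $R$ lies in $G'$.

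Every $x\in Z$ is within distance $2a$ of $R$ in $G'$. Indeed, by passing to a lower neighbor at most $a$ times, we reach the base of a heavy cone $Q'$. From there, a path of $T_Q$ of length at most $a$ leads to $r(Q')$.

Extend $R$ to a spanning tree $F$ of $G'$ by a breadth-first search from the set $V(R)$. Every vertex of $R$ is within distance $a$ of a marked vertex in $R$. Hence every vertex $x$ of $G'$ is within distance $3a$ in $F$ of some marked vertex $r(Q_x)$.

Let $x$ and $y$ be close. Then $Q_x$ and $Q_y$ are at distance at most $6a+1$ in the cone tree. The path between them consists of heavy cones, so $d_R(r(Q_x),r(Q_y))\leq a(6a+1)$. Since $a\geq9$, we get $d_F(x,y)\leq6a+a(6a+1)\leq b$.
\end{proof}

\subsection{The GROW algorithm}

The algorithm maintains a subtree $S$ of $G$. Initially $S$ consists of $o$ alone, and GROW is called on every cone of level $1$. Whenever GROW is called on a cone $Q$, the tree $S$ contains the base of the parent of $Q$ and no vertex of $Q$. The call performs the following steps.

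\begin{description}
\item[Step 1.] Compute a spine of $Q$, the set $Z$, and the tree $F$ of Lemma~\ref{lem:extend}.
\item[Step 2.] Add the forest $F-\rho$ to $S$. For every edge $\rho x$ of $F$, also add one edge of $G$ from $x$ to the base of the parent of $Q$.
\item[Step 3.] Call GROW on every maximal cone contained in $Q\setminus Z$.
\end{description}

Step 2 attaches each component of $F-\rho$ by exactly one edge. So $S$ remains a tree, and distances between its old vertices do not change. The cones in Step 3 partition $Q\setminus Z$, and the base of the parent of each lies in $Z$. Hence the condition on calls is maintained. There are at most $n$ calls, and at the end $S$ is a spanning tree.

For a cone $Q$ on which GROW is called, let $D(Q)$ be the largest distance in $S$ between two vertices in the base of its parent.

\begin{lemma}\label{lem:reset}
For every such cone, $D(Q)\leq b\,(1+\log_m(n/|Q|))$.
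\end{lemma}

\begin{proof}
For cones of level $1$ we have $D(Q)=0$. Suppose that the bound holds for $Q$, and that the call on $Q$ makes a call on $Q'$. Let $x$ and $y$ lie in the base of the parent of $Q'$. Their path in $F$ has length at most $b$. If this path avoids $\rho$, it is also a path of $S$. If it passes through $\rho$, then $d_S(x,y)\leq b+D(Q)$.

So $D(Q')\leq b+D(Q)$ in all cases. This proves the bound when $|Q'|\leq|Q|/m$.

Suppose that $|Q'|>|Q|/m$. Since $Q'$ is not heavy, its level exceeds that of $Q$ by more than $b$. Thus $x$ and $y$ are at distance more than $b$ from $\rho$ in $G_Q$, and their path in $F$ avoids $\rho$. Hence $D(Q')\leq b$.
\end{proof}

\begin{lemma}\label{lem:stretch}
The tree $S$ has distortion at most $b\,(2+\log_m n)$.
\end{lemma}

\begin{proof}
Let $xy$ be an edge of $G$ with $h(x)\geq h(y)$, and consider the call, on a cone $Q$, that adds $x$ to $S$. Either $y\in Z$, or $x\in B(Q)$ and $y$ lies in the base of the parent of $Q$. By Lemma~\ref{lem:extend}, we have $d_F(x,y)\leq b$ in the first case and $d_F(x,\rho)\leq b$ in the second. In both cases $d_S(x,y)\leq b+D(Q)$. Now apply Lemma~\ref{lem:reset}.
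\end{proof}

\begin{theorem}\label{thm:alg}
There is an algorithm that, given $G$ and integers $c\geq1$ and $m\geq2$, either correctly reports that $G$ has no tree $c$-spanner, or finds a spanning tree of distortion $\cO(c^4(1+\log_m n))$. It runs in time $2^{\cO(c^6m\log(cm))}\cdot n^{\cO(1)}$. In particular, distortion $\cO(c^4\log n/\log\log n)$ is achievable in time $2^{\poly(c)}\cdot n^{\cO(1)}$.
\end{theorem}

\begin{proof}
Run GROW. If some call finds no spine, or if the resulting tree has distortion greater than $b(2+\log_m n)$, report that there is no tree $c$-spanner. This is correct by Lemmas~\ref{lem:spine} and~\ref{lem:stretch}. Otherwise return the tree. The bounds follow from $b=\cO(c^4)$ and $\sigma=\cO(c^6m)$.

For the last statement take $m=\max(2,\lceil\sqrt{\log n}\rceil)$. Then $\log_m n=\cO(\log n/\log\log n)$. By Young's inequality,
\[
c^6m\log(cm)=\cO(c^7m^{3/2})=\cO(c^{28}+m^2)=\cO(c^{28}+\log n).\qedhere
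\]
\end{proof}

For fixed $c$ and a constant $K\geq4b$, the choice $m=\lceil n^{2b/K}\rceil$ gives distortion at most $2b+K/2\leq K$ in time $2^{n^{\cO(1/K)}}$. This matches the last statement of Theorem~\ref{thm:hard} up to the constant in the exponent.

\end{document}
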